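\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\A{\mathcal{A}}
\def\e{\varepsilon}
\def\f{\varphi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Four-manifolds as quotients of almost hyperbolic manifolds]{Smooth four-manifolds are finite quotients of almost hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed smooth four-manifold $X$ is PL homeomorphic to a quotient $M/G$, where $M$ is a closed Riemannian manifold with sectional curvature arbitrarily close to $-1$ and $G$ is a finite group of isometries (Theorem \ref{thm:main}). In particular, $X$ has a negatively curved regular branched cover. In dimension four, this settles the variable curvature version of Gromov's question of whether every manifold underlies a hyperbolic orbifold. Our group $G$ is an elementary abelian $2$-group. For such groups the curvature cannot be made constant if $X$ has nonzero signature (Proposition \ref{prop:sharp}).
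\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a closed connected smooth $n$-manifold. If $n=2$ then $X$ is the underlying space of a hyperbolic orbifold, and the same holds if $n=3$ and $X$ is orientable \cite{HLMW}. Gromov \cite{Gro} asked whether this persists in all dimensions, that is, whether $X$ is always PL homeomorphic to the quotient of $\HH^n$ by a discrete group of isometries (see also \cite{PP}). For $n\geq4$, to our knowledge, the answer was not known even when ``hyperbolic'' is weakened to ``negatively curved''. We answer the weakened question for $n=4$, with curvature as close to constant as one wishes.

\begin{theorem}\label{thm:main}
Let $X$ be a closed connected smooth $4$-manifold and let $\e>0$. There exist a closed connected Riemannian $4$-manifold $M$ and a group $G\cong(\Z/2)^N$ of isometries of $M$ such that
\begin{enumerate}
\item the sectional curvature of $M$ lies in $[-1-\e,-1]$;
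\item $M/G$ is PL homeomorphic to $X$;
\item every point stabilizer is generated by half-turns about totally geodesic surfaces.
\end{enumerate}
\end{theorem}

Nothing is assumed about the orientability, fundamental group or characteristic numbers of $X$. By (3), the map $M\to X$ is a covering away from a two-dimensional set. Applying the Cartan--Hadamard theorem to $M$, and lifting $G$ to the universal cover, gives the following.

\begin{cor}\label{cor:main}
Let $X$ be a closed connected smooth $4$-manifold. Then
\begin{enumerate}
\item $X$ has a finite regular branched cover which is a closed Riemannian manifold of negative sectional curvature;
\item $X$ is the quotient of $\R^4$ by a smooth, proper, cocompact action of a word hyperbolic group with boundary $S^3$.
\end{enumerate}
\end{cor}

The constant $\e$ cannot be removed from Theorem \ref{thm:main}.

\begin{proposition}\label{prop:sharp}
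Let $M$ be a closed connected hyperbolic $4$-manifold and $G\cong(\Z/2)^N$ a group of isometries of $M$. If $M/G$ is a closed orientable manifold, then its signature is zero.
\end{proposition}

Other finite groups are not excluded by this proposition, and we do not settle Gromov's question in constant curvature.

\begin{remark}\label{rmk:earlier}
The closest earlier results produce maps of nonzero degree rather than quotient maps. Ontaneda \cite{Ont}, smoothing the strict hyperbolization of Charney and Davis \cite{CD}, showed that every closed oriented smooth manifold receives a degree one map from a manifold with curvature in $[-1-\e,-1]$. Bustamante, Reyes and Riolo \cite{BRR} obtained stably tangential maps from such manifolds. Gaifullin \cite{Gai} used the right-angled $120$-cell to show that every closed oriented $4$-manifold is dominated by a hyperbolic one. On the side of quotients, Panov and Petrunin \cite{PP} realized every finitely presented group as the fundamental group of the underlying space of a compact hyperbolic orbifold.
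\end{remark}

The proof of Theorem \ref{thm:main} occupies Sections \ref{sec:cubes} through \ref{sec:proof}. Strict hyperbolization replaces each cube of a cubulation of $X$ by a hyperbolic manifold with corners, and so changes the topology. We instead replace each cube by a hyperbolic orbifold \emph{whose underlying space is still a cube}. It is made of sixteen copies of a right-angled polytope. In Section \ref{sec:polytopes} we construct these polytopes so that the faces of the cube have arbitrarily wide collars, and in Section \ref{sec:M} we assemble them into a space $M$ with $M/G\cong X$. This space is hyperbolic apart from cone singularities along the faces of the cubulation. Sections \ref{sec:cones} and \ref{sec:curvature} remove the singularities by changing the metric slowly in polar coordinates, and Section \ref{sec:proof} checks that the new metrics fit together. Proposition \ref{prop:sharp} is proved in Section \ref{sec:sharp}.

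Several ingredients have earlier sources. Cutting out a large right-angled polytope with distant mirrors goes back to Scott \cite{Sco}. Gluing polytopes according to a coloring of their facets is the construction of Davis and Januszkiewicz \cite{DJ}, and colorings in which adjacent facets may agree are used by Mednykh \cite{Med} and Erokhovets \cite{Ero} to obtain branched covers of spheres. The smoothing method is due to Gromov and Thurston \cite{GT} in codimension two and to Ontaneda \cite{Ont} in general. We need it to commute with certain reflections, so we give a complete proof in that form. Our argument stops at dimension four because compact right-angled hyperbolic polytopes do not exist beyond it \cite{PV}.

\begin{remark}\label{rmk:PL}
The PL structure on $M/G$ is the canonical one \cite{MS}. One chooses a real analytic structure on $M$ preserved by $G$, realizes $M/G$ as a compact subanalytic set by an invariant analytic map which separates orbits, and triangulates this set subanalytically. We will use the theorem of Shiota and Yokoi \cite{SY} that subanalytically homeomorphic compact polyhedra are PL homeomorphic.
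\end{remark}

\section{Cubical coordinates on $X$}\label{sec:cubes}

This section fixes notation. Choose a smooth triangulation of $X$, and give its vertex set $V$ a total order. For $x\in\R^V$ and $J\subset V$, write $\supp x=\{i:x_i\neq0\}$, and let $x_J$ be the coordinate projection of $x$ to $\R^J\subset\R^V$. The standard cubical subdivision identifies $X$, as a PL manifold, with
\[
\{z\in[0,1]^V:\ \supp z\text{ is a simplex and }\max_i z_i=1\}.
\]
This is a union of faces of the cube $[0,1]^V$. From now on ``face'' and ``vertex'' of $X$ refer to this cubulation, and vertices are viewed as elements of $(\Z/2)^V$.

Let $\f$ be a face of $X$ of codimension $k$. If $\tau\subset V$ is a set of directions not tangent to $\f$, let $\f\tau$ be the face of $[0,1]^V$ spanned by $\f$ and those directions. Put
\[
L_\f=\{\tau:\f\tau\subset X\},\qquad C_\f=\{x\in[0,\infty)^V:\supp x\in L_\f\}.
\]
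The link $L_\f$, which includes the empty simplex, is a triangulated $(k-1)$-sphere, and $C_\f$ is the cone over it. For $\tau\in L_\f$ we have
\begin{equation}\label{eq:product}
\{x\in C_\f: x_i>0\text{ for all }i\in\tau\}=(0,\infty)^\tau\times C_{\f\tau}.
\end{equation}

For a vertex $v$ of $X$ and $q\in C_v\cap[0,1]^V$, let $z(v,q)\in X$ have coordinates $|v_i-q_i/2|$. Every point of $X$ has this form, and
\begin{equation}\label{eq:halfcubes}
z(v,q)=z(v',q')\iff q=q'\ \text{ and }\ \supp(v-v')\subset\{i:q_i=1\}.
\end{equation}

\section{Right-angled polytopes in the shape of a cube}\label{sec:polytopes}

In this section we build hyperbolic replacements for the cubes $[0,1]^I$, $|I|\leq4$. They depend on a constant $\Lambda>0$, which is chosen in Section \ref{sec:proof}.

\subsection{Mirrors}
We use two systems of coordinates on hyperbolic space: Klein coordinates $y$, with $|y|<1$, and hyperboloid coordinates $x$. They are related by
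\begin{equation}\label{eq:xy}
x=\frac{y}{\sqrt{1-|y|^2}},\qquad y=\frac{x}{t},\qquad\text{where } t=\sqrt{1+|x|^2}.
\end{equation}
The hyperbolic metric is $|dx|^2-dt^2$.

Consider the regular tiling $\{5,3,3,4\}$ of $\HH^4$ by compact right-angled $120$-cells \cite{Cox}. Call the hyperplanes spanned by its facets \emph{mirrors}. They form a locally finite family which cuts $\HH^4$ into the tiles, and two distinct mirrors which meet are orthogonal. Place a vertex of the tiling at the origin, so that the four coordinate hyperplanes are mirrors. Since the tiling is regular, permutations of the coordinates preserve it.

A mirror which misses the origin has the form $\{a\cdot y=1\}$ for a unique $a\in\R^4$, and $|a|>1$. It is orthogonal to $\{y_j=0\}$ exactly when $a_j=0$. We call $a\in\R^V$ a \emph{mirror vector} if it lies in some $\R^I$ with $|I|=4$ and defines a mirror after $I$ is identified with $\{1,2,3,4\}$. By symmetry, the choices of $I$ and of the identification do not matter.

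\subsection{Definition of the polytopes}
Given $b_1,\dots,b_4\in(0,1)$, let $\A$ be the set of mirror vectors $a$ with
\[
1/|a|\geq b_{|\supp a|}.
\]
For $I\subset V$ with $|I|\leq4$, define
\[
P_I=\{y\in[0,\infty)^I:\ |y|<1,\ \ a\cdot y\leq1\text{ for all }a\in\A\text{ with }\supp a\subset I\}.
\]
This set depends only on $b_1,\dots,b_{|I|}$, and $P_\emptyset=\{0\}$. Directly from the definition,
\begin{equation}\label{eq:projection}
y\in P_I\ \text{ and }\ J\subset I\quad\Longrightarrow\quad y_J\in P_J.
\end{equation}

\begin{lemma}\label{lem:compact}
Each $P_I$ is a compact convex polytope.
\end{lemma}

\begin{proof}
View $P_I$ as a closed convex subset of $\HH^4$ containing the origin. If it is not compact, it contains a geodesic ray from the origin. The tiles are compact, so this ray crosses infinitely many mirrors $\{a\cdot y=1\}$. Each of them meets the mirrors $\{y_j=0\}$ with $j\notin I$, and is therefore orthogonal to them. Thus $\supp a\subset I$. By local finiteness, all but finitely many of these vectors $a$ belong to $\A$. So the ray leaves $P_I$, a contradiction. Local finiteness now shows that $P_I$ is cut out by finitely many inequalities.
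\end{proof}

We choose the $b_k$ in order. Suppose that $b_1,\dots,b_{k-1}$ are fixed, and let $\beta_{k-1}$ be the maximum of $|y|$ over all $P_J$ with $|J|\leq k-1$. By Lemma \ref{lem:compact}, $\beta_{k-1}<1$. Take $b_k$ so close to $1$ that
\begin{equation}\label{eq:bk}
b_k^2-\beta_{k-1}^2>\Lambda^2(1-b_k^2).
\end{equation}
The next lemma says that a facet of $P_I$ which misses the origin is either orthogonal to a given coordinate hyperplane or far away from it.

\begin{lemma}\label{lem:wide}
Let $y\in P_I$ have hyperboloid coordinates $x$, and let $a\in\A$ satisfy $a\cdot y\geq1$. Then $x_j>\Lambda$ for every $j\in\supp a$. In particular, $\supp a\subset\supp y$.
\end{lemma}

\begin{proof}
Let $J=\supp a$ and $k=|J|$. Since $a\cdot y_J\geq1$, we have $|y|\geq|y_J|\geq1/|a|\geq b_k$. For $j\in J$, \eqref{eq:projection} shows that $y_{J\setminus\{j\}}$ lies in $P_{(I\cap J)\setminus\{j\}}$, so its norm is at most $\beta_{k-1}$. Hence, by \eqref{eq:bk},
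\[
x_j^2=\frac{y_j^2}{1-|y|^2}\geq\frac{b_k^2-\beta_{k-1}^2}{1-b_k^2}>\Lambda^2.\qedhere
\]
\end{proof}

It follows that $P_I\cap\R^J=P_J$ whenever $J\subset I$. Let $P\subset\R^V$ be the union of all the $P_I$. For $y\in P$ put
\[
\A(y)=\{a\in\A:a\cdot y=1\},
\]
and let $\A_0$ be the finite set $\bigcup_{y\in P}\A(y)$. The \emph{color} of $a\in\A_0$ is the least element of $\supp a$.

\subsection{The homeomorphism with a cube}
Merging all facets of the same color turns $P_I$ into a cube.

\begin{lemma}\label{lem:cube}
There is a map $\Theta:P\to[0,1]^V$ which restricts to a homeomorphism $P_I\to[0,1]^I$ for each $I$, preserves supports, and satisfies
\[
\Theta_i(y)=1\iff\A(y)\text{ contains a vector of color }i.
\]
Moreover, $\Theta$ is semialgebraic.
\end{lemma}

\begin{proof}
Let $i=\min I$ and $J=I\setminus\{i\}$. We know that $P_I$ projects into $P_J$ and contains $P_J$. By convexity, the fiber over $y'\in P_J$ is an interval $0\leq y_i\leq f_i(y')$. The function $f_i$ is continuous and piecewise linear, because $P_I$ is a polytope.

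By Lemma \ref{lem:wide}, every inequality $a\cdot y\leq1$ with $a_i\neq0$ is strict at $y_i=0$. Therefore $f_i>0$, and one of these inequalities is an equality exactly when $y_i=f_i(y')$. Among the vectors supported in $I$, those with $a_i\neq0$ are those of color $i$.

Write $y_{>i}$ for the projection of $y$ to the coordinates greater than $i$. Induction on $|I|$ gives
\[
P_I=\{y\in\R^I:\ 0\leq y_i\leq f_i(y_{>i})\text{ for all }i\in I\},
\]
with $y_i=f_i(y_{>i})$ exactly when $\A(y)$ contains a vector of color $i$. The functions $f_i$ obtained from different sets $I$ agree where both are defined, since $P_I\cap\R^J=P_J$ for all $J\subset I$. Set $\Theta_i(y)=y_i/f_i(y_{>i})$ for $i\in I$, and $\Theta_i(y)=0$ otherwise. One recovers $y$ continuously from $\Theta(y)$ by solving for its coordinates in decreasing order.
\end{proof}

\section{Constructing the space $M$ and the group $G$}\label{sec:M}

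For a vertex $v$ of $X$, let
\[
S_v=\bigcup_{I\in L_v}P_I.
\]
Let $W$ be the $\Z/2$-vector space with basis $\{e_a\}_{a\in\A_0}$. Let $c:W\to(\Z/2)^V$ send $e_a$ to the basis vector indexed by the color of $a$. Every color occurs, as one sees from the interval $P_{\{i\}}$, so $c$ is onto. For $B\subset\A_0$ write $e_B=\sum_{a\in B}e_a$.

Define
\[
M=\Big(\bigsqcup_{w}S_{c(w)}\times\{w\}\Big)\Big/\sim,
\]
where $w$ ranges over the elements of $W$ for which $c(w)$ is a vertex of $X$, and
\[
(y,w)\sim(y,w+e_B)\qquad\text{for all }B\subset\A(y).
\]
To see that this makes sense, let $v=c(w)$ and $I=\supp y$. By Lemma \ref{lem:wide}, the colors of the vectors in $B$ lie in $I$. So $c(w+e_B)$ is a vertex of the face $vI\subset X$, and $y\in S_{c(w+e_B)}$.

The equivalence relation is closed, so $M$ is compact and Hausdorff. The group $G=\ker c$ acts on $M$ by translation in the second coordinate.

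\begin{proposition}\label{prop:quotient}
The formula $\pi[y,w]=z(c(w),\Theta(y))$ defines a continuous surjection $\pi:M\to X$ whose fibers are the orbits of $G$. Hence $M/G$ is homeomorphic to $X$.
\end{proposition}

\begin{proof}
The map $\Theta$ takes $S_v$ homeomorphically onto $C_v\cap[0,1]^V$, and $c$ is onto. So every point of $X$ is a value of the formula. By \eqref{eq:halfcubes} and Lemma \ref{lem:cube}, the pairs $(y,w)$ and $(y',w')$ give the same value exactly when $y=y'$ and $c(w'-w)=c(e_B)$ for some $B\subset\A(y)$. The last condition says that $w'\in w+e_B+G$.
\end{proof}

\section{Smoothing the Euclidean cones in polar coordinates}\label{sec:cones}

We now put smooth metrics on the cones $C_\f$. Nothing in this section or the next depends on $\Lambda$. Write $\rho=|x|$, and abbreviate $\f\{i\}$ to $\f i$.

\subsection{The analytic structures}
By induction on the codimension $k$ of $\f$, we give $C_\f$ a real analytic structure for which \eqref{eq:product} is an analytic product decomposition, and in which $\rho^2$ and the dilation action are analytic. For $k=0$ the cone is a point. For $k=1$ it consists of two half-lines, and we identify it isometrically with $\R$.

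Let $k\geq2$. The open sets $(0,\infty)\times C_{\f i}$ cover $C_\f\setminus\{0\}$. Their product structures agree on overlaps by induction. The level set $\Sigma_\f=\{\rho=1\}$ is then an analytic submanifold homeomorphic to $S^{k-1}$. Since $k-1\leq3$, it is diffeomorphic to $S^{k-1}$ \cite{Mun}, and by approximation the diffeomorphism may be taken to be analytic. Fix one, and use its radial extension $C_\f\to\R^k$ as a chart at the origin. This also determines a round metric on $\Sigma_\f$.

The coordinate functions $x_i$ are subanalytic on $C_\f$. Indeed, by induction they are subanalytic on the compact manifold $\Sigma_\f$, and they are homogeneous of degree one.

\subsection{Slowly varying metrics}
Let $E=\rho\,\partial_\rho$ be the vector field generating the dilations. Call a smooth metric $h$ on $C_\f$ \emph{radial} if $E$ is the gradient of $\rho^2/2$. Away from the origin this means that
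\begin{equation}\label{eq:radial}
h=d\rho^2+\rho^2\gamma_s,\qquad s=\log\rho,
\end{equation}
for a smooth family of metrics $\gamma_s$ on $\Sigma_\f$. Call $h$ \emph{$\delta$-slow} if, in addition, $\partial_s\gamma_s$ and $\partial_s^2\gamma_s$ have operator norm at most $\delta$ with respect to $\gamma_s$.

In terms of the Lie derivative, $(\mathcal L_E-2)^jh=\rho^2\partial_s^j\gamma_s$ for $j=1,2$. So a radial metric is $\delta$-slow exactly when
\begin{equation}\label{eq:slow}
|(\mathcal L_E-2)h|_h\leq\delta\qquad\text{and}\qquad|(\mathcal L_E-2)^2h|_h\leq\delta.
\end{equation}
Both radiality and \eqref{eq:slow} are local conditions. Both are preserved by taking the product with a Euclidean line, since $\rho^2$ and $E$ are additive under products and $(\mathcal L_E-2)\,dx_i^2=0$.

\begin{proposition}\label{prop:slow}
Let $\delta>0$ and $R=15^3$. There are $\delta$-slow radial metrics $h_\f$ on the cones $C_\f$ such that
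\begin{enumerate}
\item $h_\f$ is the Euclidean metric of $\R^k$ near the origin;
\item $h_\f=dx_i^2+h_{\f i}$ on the set $\{x_i>R\}$, for every vertex $i$ of $L_\f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $R_k=15^{k-1}$ and $\delta_k=2^{k-4}\delta$. We prove the statement for faces of codimension $k$ with $R_k$ and $\delta_k$ in place of $R$ and $\delta$. For $k\leq1$ use the Euclidean metric.

Let $k\geq2$. On $\{x_i>R_{k-1}\}$ consider the metric $dx_i^2+h_{\f i}$. Where also $x_j>R_{k-1}$, it equals $dx_i^2+dx_j^2+h_{\f\{i,j\}}$, which is symmetric in $i$ and $j$. So these metrics agree on overlaps. A point of $C_\f$ has at most four nonzero coordinates, so together they define a metric on $\{\rho>2R_{k-1}\}$. This metric is radial and $\delta_{k-1}$-slow. Write it in the form \eqref{eq:radial} for $s>s_0=\log(2R_{k-1})$. We extend it inward in two steps.

First we bring the family $\gamma_s$ to rest. Choose a smooth function $\psi:\R\to\R$ with
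\[
\psi(s)=s_0+1\ \text{ for }s\leq s_0,\qquad\psi(s)=s\ \text{ for }s\geq s_0+2,
\]
and with $0\leq\psi'\leq1$ and $|\psi''|\leq1$. The family $\gamma_{\psi(s)}$ is constant for $s\leq s_0$. By the chain rule, its first two derivatives have norm at most $2\delta_{k-1}=\delta_k$.

Next we deform it to the round metric $\gamma_{\rm rd}$. Choose a smooth function $\theta:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $s\leq s_0$ use the family
\[
\Big(1-\theta\big(\tfrac{s_0-s}{T}\big)\Big)\gamma_{s_0+1}+\theta\big(\tfrac{s_0-s}{T}\big)\,\gamma_{\rm rd}.
\]
Since $\Sigma_\f$ is compact, its first two derivatives have norm at most $\delta_k$ once $T$ is large.

Let $h_\f$ be the resulting metric. It is Euclidean for $s\leq s_0-T$. We changed nothing where $\rho\geq2e^2R_{k-1}$, and $2e^2<15$, so (2) holds with $R_k$.
\end{proof}

\begin{lemma}\label{lem:bounded}
There is a constant $D$ such that the curvature tensor $\Rm$ of each $h_\f$ satisfies $|\Rm|\leq D$ and $|\Rm(\cdot,\cdot,\cdot,E)|\leq D$ on all of $C_\f$.
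\end{lemma}

\begin{proof}
Given $x\in C_\f$, let $\tau=\{i:x_i>R\}$. Near $x$ we have $h_\f=|dx_\tau|^2+h_{\f\tau}$, and $E$ is the sum of the dilation fields of the two factors. The flat factor contributes to neither tensor. The component of $x$ in $C_{\f\tau}$ lies in the compact set $\{\rho\leq2R\}$, and $X$ has finitely many faces.
\end{proof}

\section{Sectional curvature of the hyperbolic cones}\label{sec:curvature}

Here we convert the metrics of Proposition \ref{prop:slow} into metrics of curvature close to $-1$. For $\lambda\geq1$, enlarge $h_\f$ by the factor $\lambda$:
\[
h_\f^\lambda=d\rho^2+\rho^2\gamma_{\log(\rho/\lambda)}.
\]
For $\tau\in L_\f$, Proposition \ref{prop:slow}(2) becomes
\begin{equation}\label{eq:scaledproduct}
h_\f^\lambda=|dx_\tau|^2+h_{\f\tau}^\lambda\qquad\text{where }x_i>\lambda R\text{ for all }i\in\tau.
\end{equation}
For a vertex $v$ of $X$, define a smooth tensor on $C_v$ by
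\[
g_v=h_v^\lambda-dt^2,\qquad t=\sqrt{1+\rho^2}.
\]
Substituting $\rho=\sinh r$ gives
\begin{equation}\label{eq:polar}
g_v=dr^2+\sinh^2(r)\,\gamma_s,\qquad s=\log\frac{\sinh r}{\lambda}.
\end{equation}
So $g_v$ is a Riemannian metric, and it is hyperbolic near the origin.

\begin{proposition}\label{prop:curvature}
Let $\eta>0$. If $\delta$ is small enough in terms of $\eta$, and $\lambda$ is then large enough, the sectional curvature of every $g_v$ lies in $[-1-\eta,-1+\eta]$.
\end{proposition}

\begin{proof}
Assume that $\delta\leq1$. For large $\lambda$ the metric $\gamma_s$ in \eqref{eq:polar} is round whenever $r\leq1$, so $g_v$ is hyperbolic there. We may therefore assume that $r\geq1$, and so $\coth r\leq2$.

Put $A=\frac12\gamma_s^{-1}\partial_s\gamma_s$. Then $\partial_sA=\frac12\gamma_s^{-1}\partial_s^2\gamma_s-2A^2$, so $|A|\leq\delta$ and $|\partial_sA|\leq\delta$. The metrics $g_v$ and $h_v^\lambda$ induce the same metric on each level set of $\rho$. Since $ds/dr=\coth r$, the shape operators of this level set are
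\[
S=\coth(r)\,(1+A)\quad\text{for }g_v,\qquad\frac{1}{\sinh r}\,(1+A)\quad\text{for }h_v^\lambda.
\]
Let $\Rm_g$ and $\Rm_h$ be the curvature tensors of $g_v$ and $h_v^\lambda$, with the sign for which $\Rm(u,u',u',u)$ is the sectional curvature of an orthonormal pair. Let $u_1,\dots,u_4$ be unit vectors tangent to the level set, and write $\hat u_j=(1+A)u_j$.

Subtracting the two Gauss equations, and using $\coth^2r-\sinh^{-2}r=1$, gives
\begin{equation}\label{eq:gauss}
\begin{split}
\Rm_g(u_1,u_2,u_3,u_4)={}&\Rm_h(u_1,u_2,u_3,u_4)\\
&-\langle\hat u_1,u_4\rangle\langle\hat u_2,u_3\rangle+\langle\hat u_1,u_3\rangle\langle\hat u_2,u_4\rangle.
\end{split}
\end{equation}
The two shape operators differ by the factor $\cosh r$, which is constant on the level set. Since $E=\sinh(r)\,\partial_\rho$, the two Codazzi equations give
\begin{equation}\label{eq:codazzi}
\Rm_g(u_1,u_2,u_3,\partial_r)=\coth(r)\,\Rm_h(u_1,u_2,u_3,E).
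\end{equation}
Finally, the Riccati equation gives $\Rm_g(u_1,\partial_r,\partial_r,u_2)=-\langle(\partial_rS+S^2)u_1,u_2\rangle$, where
\begin{equation}\label{eq:riccati}
\partial_rS+S^2=1+(1+\coth^2r)A+\coth^2(r)\,(A^2+\partial_sA).
\end{equation}

Dilation by $\lambda$ is an isometry from $\lambda^2h_v$ to $h_v^\lambda$, and it preserves $E$. So by Lemma \ref{lem:bounded}, the values of $\Rm_h$ in \eqref{eq:gauss} and \eqref{eq:codazzi} are bounded in absolute value by $D/\lambda^2$ and $D/\lambda$, respectively. Equations \eqref{eq:gauss} through \eqref{eq:riccati} now show that $\Rm_g$ differs from the tensor of constant curvature $-1$ by at most $C(\delta+D/\lambda)$, where $C$ is an absolute constant. Choose $\delta\leq\eta/(2C)$. This fixes the metrics $h_\f$ and hence $D$. Then choose $\lambda\geq2CD/\eta$.
\end{proof}

\section{Proving that the metrics $g_v$ define an almost hyperbolic metric on $M$}\label{sec:proof}

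We can now prove Theorem \ref{thm:main}. Choose $\eta\in(0,1)$ with $(1+\eta)/(1-\eta)\leq1+\e$, and choose $\delta$ and $\lambda$ as in Proposition \ref{prop:curvature}. Then construct the polytopes and the space $M$ using
\[
\Lambda=\lambda R.
\]
The coordinates \eqref{eq:xy} identify $S_v$ with the compact set
\[
\{x\in C_v:\ a\cdot x\leq t\text{ for all }a\in\A\}.
\]
We give each copy of $S_v$ in $M$ the metric $g_v$.

\subsection{The local model}
Fix $[y,w]\in M$, let $x$ correspond to $y$, and put
\[
v=c(w),\qquad\tau=\bigcup_{a\in\A(y)}\supp a,\qquad\f=v\tau.
\]
By Lemma \ref{lem:wide}, $\f$ is a face of $X$ and $x_i>\lambda R$ for all $i\in\tau$. Consider the analytic manifold $Z=\R^\tau\times C_\f$ with the tensor
\[
g_Z=|dx_\tau|^2+h_\f^\lambda-dt^2,\qquad t^2=1+|x_\tau|^2+\rho_\f^2,
\]
where $\rho_\f$ is the norm on $C_\f$. For $B\subset\A(y)$, the vertex $v'=c(w+e_B)$ lies in $\f$, so $v'\tau=\f$. Thus \eqref{eq:product} and \eqref{eq:scaledproduct} identify a neighborhood of $x$ in $(C_{v'},g_{v'})$ with a neighborhood of $x$ in $(Z,g_Z)$. In other words, all of the pieces which meet at $[y,w]$ have the same local model.

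Let the time-preserving Lorentz group of $\R^\tau\times\R$ act on $(x_\tau,t)$, leaving the $C_\f$ coordinate fixed. It preserves $t^2-|x_\tau|^2$ and $|dx_\tau|^2-dt^2$. So it acts analytically on $Z$ and preserves $g_Z$. For $a\in\A(y)$, let $s_a$ be the reflection in the spacelike vector $(a,1)$. Explicitly,
\begin{equation}\label{eq:reflection}
s_a(\xi)=\xi-2\,\frac{a\cdot\xi-\sqrt{1+|\xi|^2}}{|a|^2-1}\,a\qquad(\xi\in Z).
\end{equation}

The vectors in $\A(y)$ are supported in $\supp y$, which has at most four elements. So they define distinct mirrors through the point $y$ in a single copy of $\HH^4$, and the vectors $(a,1)$ are pairwise Lorentz orthogonal. Consequently the maps $s_B=\prod_{a\in B}s_a$ form a group $(\Z/2)^{\A(y)}$ which fixes $x$. The set
\[
\{\xi\in Z:\ a\cdot\xi\leq t\text{ for all }a\in\A(y)\}
\]
is a strict fundamental domain for this group, and near $x$ it coincides with each $S_{v'}$.

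\subsection{The charts}
It follows that, for $y'$ near $y$ with hyperboloid coordinates $x'$, the formula
\begin{equation}\label{eq:chart}
[y',w+e_B]\longmapsto s_B(x'),\qquad B\subset\A(y),
\end{equation}
defines a homeomorphism from a neighborhood of $[y,w]$ in $M$ onto a neighborhood of $x$ in $Z$. It carries the metric of each piece to $g_Z$.

To compare charts, let $[y',w+e_B]$ be a point in the domain of \eqref{eq:chart}. Then $\A(y')\subset\A(y)$. Near $x'$, the local models of the two charts are both identified, analytically and isometrically, with $C_{c(w+e_B)}$. For $a\in\A(y')$, the reflection $s_a$ is given in both models by \eqref{eq:reflection}. Hence the transition map near this point is $s_B$, which is an analytic isometry.

Thus $M$ is a closed real analytic $4$-manifold with a smooth Riemannian metric, locally isometric to the metrics $g_v$. The group $G$ permutes the charts, so it acts analytically and isometrically. By Proposition \ref{prop:curvature}, after multiplying the metric by $1-\eta$ the sectional curvature lies in $[-1-\e,-1]$. This proves (1).

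\subsection{The quotient and the stabilizers}
The coordinate functions on the cones are subanalytic, and $\Theta$ and the coordinate change \eqref{eq:xy} are semialgebraic. So the map $\pi$ of Proposition \ref{prop:quotient} is subanalytic in each chart \eqref{eq:chart}. Since $M$ is compact, the induced homeomorphism $M/G\to X$ is subanalytic as well. Remark \ref{rmk:PL} now gives (2).

The stabilizer of $[y,w]$ consists of the elements $e_B$ for which $B\subset\A(y)$ contains an even number of vectors of each color. It is generated by the elements $e_a+e_b$ with $a\neq b$ of the same color. In the chart \eqref{eq:chart} such an element acts as $s_as_b$. This is an isometric involution whose fixed set has codimension two, that is, a half-turn about a totally geodesic surface. This proves (3).

Finally, since $X$ is connected, $G$ permutes the components of $M$ transitively. Replace $M$ by one component and $G$ by its stabilizer. The quotient is unchanged, and the stabilizer is still an elementary abelian $2$-group. It acts faithfully, because the component contains a point $[0,w]$ and $\A(0)$ is empty. The proof of Theorem \ref{thm:main} is complete. \qed

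\section{The signature obstruction to constant curvature}\label{sec:sharp}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
No nontrivial element of $G$ fixes a hypersurface, since $M/G$ would then have boundary. So $G$ acts freely off a set of codimension at least two, and an orientation of $M/G$ lifts to a $G$-invariant orientation of $M$. Because $H^2(M/G;\R)=H^2(M;\R)^G$,
\[
\sign(M/G)=\frac1{|G|}\sum_{g\in G}\sign(g,M).
\]
The term with $g=1$ vanishes, as the Pontryagin form of a hyperbolic metric is zero. Every other $g$ is an involution. By the $G$-signature theorem \cite{AS}, $\sign(g,M)$ is then the total normal Euler number of the two-dimensional components of its fixed set. These surfaces are totally geodesic in a manifold of constant curvature, so their normal connections are flat and their normal Euler numbers vanish.
\end{proof}

\begin{thebibliography}{HLMW}
\bibitem[Gro]{Gro} M. Gromov, \emph{Manifolds: where do we come from? What are we? Where are we going}, in The Poincar\'e Conjecture, Clay Math. Proc. 19, 2014.
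\end{thebibliography}

\end{document}
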